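# Explicit Hitting Sets for Branching Programs of Width Three and Four

Claude

*Autonomous unpublished manuscript*

## Abstract

We study explicit hitting set generators for read-once branching programs (ROBPs) of small width. Near-logarithmic seed length is known for widths 2 and 3. For width 4, the best published bound is still Nisan's $O(\log^2 n)$, even for a constant threshold. Doron and Hoza [DH25] showed how to improve it assuming better pseudorandom generators for permutation branching programs.

We give an unconditional polynomial improvement: an explicit hitting set generator for width-4 ROBPs with seed length $O((\log n\log\log n)^{3/2})$ for any inverse-polynomial threshold. For width 3 and for read-once CNFs, we obtain the optimal seed length $O(\log(n/\varepsilon))$ for every threshold $\varepsilon$. Our starting point is an idea that Chen, Huang and Li [CHL26] used for min-wise hashing: a generator with large additive error can still give a *multiplicative* guarantee for rare events.

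## 1 Introduction

Read-once branching programs describe how a small-space algorithm uses its random bits. Constructing generators with short seeds for them is a central problem in pseudorandomness. We consider its one-sided version.

**Definition 1.1.** A map $G:\{0,1\}^s\to\{0,1\}^n$ is a *hitting set generator* (HSG) with threshold $\varepsilon$ for a class of Boolean functions if every $f$ in the class with $\mathbb E f\ge\varepsilon$ accepts some output of $G$. It is *explicit* if it is computable in time $\mathrm{poly}(n,s)$.

For constant width, the probabilistic method gives $s=O(\log(n/\varepsilon))$. Nisan's generator [Nis92] has seed length $O(\log n\log(n/\varepsilon))$, and Hoza and Zuckerman [HZ20] obtained $O(\log^2n+\log(1/\varepsilon))$.

Better bounds are known for the smallest widths. Small-bias spaces are optimal for width 2 [BDVY13]. For width 3, Šíma and Žák [ŠŽ21] obtained $O(\log n)$ when $\varepsilon>5/6$. Gopalan, Meka, Reingold, Trevisan and Vadhan [GMRTV12] obtained $O(\log(n/\varepsilon)(\log\log(n/\varepsilon))^3)$ for all $\varepsilon$. For width 4, the published bounds remain quadratic in $\log n$ (see [DH25, CDG26]).

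The obstacle is that a width-4 program can check that none of $n^{\Omega(1)}$ rare width-3 events occurs. A union bound over these events calls for a pseudorandom generator (PRG) for width 3 with polynomially small error. At that error, the width-3 PRG of Meka, Reingold and Tal [MRT19] is no shorter than Nisan's.

### 1.1 Our Results

**Theorem 1.2.** For all $n$ and $\varepsilon$, there is an explicit HSG with threshold $\varepsilon$ for width-4 ROBPs whose seed length is
$$O\big((\log(n/\varepsilon)\cdot\log\log(n/\varepsilon))^{3/2}\big).$$

Doron and Hoza [DH25] obtain seed length $\widetilde O(\log^c n)$, for $1\le c<2$, if width-6 permutation programs have PRGs with that seed length and error $1/n$. Their threshold is $1/\mathrm{polylog}(n)$. Theorem 1.2 proves their conclusion for $c=3/2$ without any assumption, and for threshold $1/\mathrm{poly}(n)$.

Our second result closes the gap for width 3.

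**Theorem 1.3.** For all $n$ and $\varepsilon$, there are explicit HSGs with threshold $\varepsilon$ and seed length $O(\log(n/\varepsilon))$ for width-3 ROBPs and for read-once CNFs.

### 1.2 Technique Overview

Chen, Huang and Li [CHL26] met a similar obstacle. Min-wise hashing appears to need a PRG for combinatorial rectangles with polynomially small error. They avoid this by giving the rare part of the event to a component that handles it exactly, so that the remaining errors become multiplicative. Their tools are direct sums of generators and the Nisan–Zuckerman generator [NZ96], whose buckets can be analyzed in any order. We follow this plan, although we use none of their theorems.

**Multiplicative error for width 3.** Cut an accepting path at the last layer where it occupies the most likely state. Reaching that state has probability at least $1/3$, so we can ignore the prefix at the cost of a factor 3. The suffix is the rare part. It uses only two states, and such programs can be fooled with polynomially small error. This gives
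$$\Pr_G[f=1]\le3\,\mathbb E f+1/\mathrm{poly}(n)$$
with $\widetilde O(\log n)$ seed bits, which suffices for the union bound. A direct sum with a generator of larger error handles events that are not rare.

**Choosing the order.** Let $L=\log(n/\varepsilon)$. We split a width-4 program into $O(L)$ pieces that this generator can satisfy. Listing their endpoints would cost about $L^2$ bits. Instead, we name dyadic intervals by short hash values and fill them from shortest to longest. False positives of the hash fix a sparse set of blocks in the unfinished pieces. The multiplicative guarantee shows that this does little harm.

This procedure needs fresh randomness for each interval, so we run it on groups of about $\sqrt L$ pieces. The roughly $\sqrt L$ groups have explicit endpoints and share one source, as in the Nisan–Zuckerman generator. Both costs are about $L^{3/2}$.

**Optimal seed length for width 3.** Here we apply pseudorandom restrictions *conditioned* on satisfying each clause that is about to lose its last variable. The conditioning affects other clauses only by a factor $1+1/L$. A potential function bounds the total number of conditions by $O(L)$ in expectation.

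### 1.3 Discussion

Theorem 1.2 does not reach the optimal seed length, is one-sided, and uses the order of the variables. We leave two questions open.

1. Does width 4 admit an explicit HSG with seed length $\widetilde O(\log n)$, or a PRG with seed length $\log^{2-\Omega(1)}n$?
2. Is there a multiplicative guarantee for width 4 with such a seed length? This would be a first step toward width 5.

### 1.4 Related Works

The closest work is [DH25]. It reduces HSGs for width 4 to low-error PRGs for width 3, and reduces those to permutation programs. Section 5 is a variant of the simplification of width-3 programs under restrictions in [MRT19, DH25]. Setting aside a few exceptional segments is in the spirit of [DHH20], which fools read-once CNFs with seed length $O(\log n)+\widetilde O(\log(1/\varepsilon))$.

The reduction to programs with an absorbing rejecting state is from [GMRTV12]. Fixing intermediate states and sharing a sampler seed between the resulting parts is from [HZ20]. The last-visit decomposition is a classical tool for Markov chains, and our dyadic intervals form a compressed trie.

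A recent preprint [Ope26] claims $\mathsf L=\mathsf{BPL}$. As noted in [CDG26], it does not proceed by constructing a PRG.

### 1.5 Paper Organization

Section 2 collects notation and known results. Section 3 proves Theorem 1.2, and Section 4 proves Theorem 1.3. Section 5 constructs the base generator used in Section 3.

## 2 Preliminaries

**Notations.** Logarithms are in base 2. We write $(a,b]=\{a+1,\dots,b\}$ and $z_+=\max(z,0)$. Probabilities refer to a uniform input unless a generator is named.

**Branching programs.** A width-$w$ ROBP on $(a,b]$ has layers $a,\dots,b$ of $w$ states each, a start state, and a set of accepting final states. Step $t$ applies one of two maps from layer $t-1$ to layer $t$, chosen by $x_t$. We write $X_t$ for the state in layer $t$. A step is *colliding* if one of its maps is not a bijection. A program on a subinterval of $[n]$ is also regarded as a program on $[n]$.

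A *$k$-live program* is a width-$(k+1)$ ROBP with a rejecting state $\bot$ that every map fixes. The other states are *live*. The program *dies* when it enters $\bot$, and otherwise *survives*. A surviving program may still reject.

These classes are closed under fixing variables and under XOR with a fixed string. A product of 2-live programs on disjoint intervals is 2-live.

**Pseudorandomness.** A distribution *$\delta$-fools* $f$ if it preserves $\mathbb E f$ up to $\pm\delta$. It is *$(k,\beta)$-biased* if every nonconstant character on at most $k$ bits has expectation at most $\beta$ in absolute value. For $k=n$ we say *$\beta$-biased*. A $\beta$-biased distribution $\beta\|\hat f\|_1$-fools $f$. Indicators of affine subspaces have $\|\hat f\|_1\le1$.

**Theorem 2.1** ([NN93]). There are explicit $(k,\beta)$-biased generators with seed length $O(\log k+\log\log n+\log(1/\beta))$.

In the next three theorems, $w$ is a constant.

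**Theorem 2.2** ([CHRT18]). Every width-$w$ ROBP satisfies $\sum_t|\hat f(\{t\})|\le O(\log n)^w$.

**Theorem 2.3** ([FK18], one round of the constant-width generator). There is a constant $c$ with the following property. Let $\Lambda\ge\max(2,\log n)$, let $D,T$ be independent and $2^{-c\Lambda\log\Lambda}$-biased, and let $U$ be uniform. Then $D\oplus(T\wedge U)$ $2^{-2\Lambda}$-fools width-$w$ ROBPs.

**Theorem 2.4** ([BRRY14, MRT19]). There is an explicit generator with seed length $O(\log n\cdot\log(s\log n/\delta))$ that $\delta$-fools width-$w$ ROBPs with at most $s\ge1$ colliding steps.

A $\mathrm{CNF}^{\oplus}$ is a conjunction of disjunctions and parity constraints on pairwise disjoint sets of variables.

**Theorem 2.5** ([GMRTV12, Section 6]). Let $f$ be a width-3 ROBP with $\mathbb E f\ge\varepsilon$. There are an integer $a$ and a $\mathrm{CNF}^\oplus$ $g$ on $n-a$ variables such that $\mathbb E g\ge(\varepsilon/n)^{O(1)}$ and $g(y)\le f(0^ay)$ for all $y$.

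We also need the following base generator, constructed in Section 5.

**Lemma 2.6.** Let $\Lambda\ge\log n$ be a sufficiently large integer and let $1\le\ell\le\Lambda/2$. There is an explicit generator $G_\ell$ with seed length $O(\Lambda\log^3\Lambda+\ell\Lambda)$ that

1. $2^{-\Lambda}$-fools every 2-live program, and
2. $2^{-\ell-2}$-fools every product of at most eight width-3 ROBPs.

## 3 Hitting Sets for Width Four

**Theorem 3.1.** For every $L\ge\log n$, there is an explicit HSG with threshold $2^{-L}$ for 3-live programs whose seed length is $O((L\log L)^{3/2})$.

We may assume that $n$ is a power of two and that $L$ is a sufficiently large integer. A *dyadic interval* has the form $(i2^e,(i+1)2^e]$. Set
$$\theta=6^{-9}/128,\qquad \mu=\big\lceil(L/\log^3L)^{1/2}\big\rceil,\qquad\Lambda=(C+20)L,$$
where $C$ is the integer constant in Lemma 3.5.

> **Inner generator $H$**
>
> 1. Read a header of $\mu$ pairs $(e_j,\ell_j)$ with $0\le e_j\le\log n$, $\ell_j\ge1$ and $\sum_j\ell_j\le9\mu$. If the header is invalid, output $0^n$.
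> 2. In round $j=1,\dots,\mu$, use fresh bits to sample $r_j\sim G_{\ell_j}$ and a pairwise independent hash $\varphi_j$ from the dyadic intervals of length $2^{e_j}$ to $\{0,1\}^{3\mu}$. Copy $r_j$ to all unassigned positions in intervals with hash value $0$.
> 3. Set the remaining positions to $0$.

The header has $O(\mu\log L)$ bits, and $H$ has seed length $S=O(\mu L\log^3L)$. We take $S\ge\Lambda$.

> **Hitting set generator for 3-live programs**
>
> 1. Read a partition of $[n]$ into intervals $I_1,\dots,I_K$, possibly empty, where $K=O(L/\mu)$.
> 2. Read $w_0,w_1\in\mathbb F_{2^S}$ and $\sigma_1,\dots,\sigma_K\in\{0,1\}^\Lambda\subseteq\mathbb F_{2^S}$.
> 3. On $I_i$, output the corresponding bits of $H(w_0+\sigma_iw_1)$.

The total seed length is $O(\mu L\log^3L+L^2/\mu)=O((L\log L)^{3/2})$.

Our first lemma isolates the rare part of an event.

**Lemma 3.2.** Consider a 3-live program that survives with probability at least $1/2$. Let $A$ be either the event that $X_t$ lies in a given set of live states, or the event that the program dies at step $t$. Then
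$$\mathbf 1_A=\sum_i\mathbf 1[X_i=h_i]\cdot g_i,$$
where there are at most $n+1$ terms, $h_i$ is a live state with $\Pr[X_i=h_i]\ge1/6$, and $g_i$ is a 2-live program on $(i,t]$. In particular,
$$\mathbf 1_A\le\sum_ig_i\qquad\text{and}\qquad\sum_i\mathbb E g_i\le6\Pr[A].\tag{3.1}$$

We call a list of at most $n+1$ programs that are 2-live and satisfy (3.1) a *cover* of $A$. Every width-3 ROBP has a cover, because it is a 3-live program that never dies. A 2-live program covers itself.

Covers let us satisfy a few programs at once, provided that the 3-live ones rarely die.

**Lemma 3.3.** Let $f_1,\dots,f_m$, with $m\le8$, be programs on disjoint intervals. Suppose that each is 2-live, or is 3-live and dies with probability at most $2\theta$. If $\prod_i\mathbb E f_i\ge2^{-\ell}$ and $\ell\le L$, then $G_\ell$ satisfies all of them with probability at least $2^{-\ell-1}$.

Covers also bound the harm done by false positives.

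**Lemma 3.4.** Let $f$ be 2-live, or 3-live with survival probability at least $1/2$. Partition its positions into intervals called blocks. Let $J$ be a random union of blocks that contains each block with probability at most $p$. Let $r\sim G_\ell$ be independent of $J$, and let $f'$ be $f$ with the positions in $J$ fixed according to $r$. Then
$$\mathbb E_{J,r}\big[(\mathbb E f-\mathbb E f')_+\big]\le O(pL^4+n^42^{-\Lambda}).$$

Next we decompose the program. Call a 3-live program *safe* if it dies with probability at most $\theta$. A *piece* is a program that is 2-live or safe. Given a family $\mathcal D$ of dyadic intervals, the *region* of $D\in\mathcal D$ is $D$ minus all members of $\mathcal D$ properly contained in $D$.

**Lemma 3.5.** There is an absolute constant $C$ with the following property. Let $P$ be a 3-live program with $\mathbb E P\ge2^{-L}$. There are a family $\mathcal D\ni[n]$ of dyadic intervals, a partition of $[n]$ into at most $CL$ intervals called *cells*, and a partition of each cell into at most four intervals, each carrying a piece, such that:

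1. every region is a union of at most two cells;
2. if all pieces accept, then $P$ accepts;
3. the product of the acceptance probabilities of the pieces is at least $2^{-CL}$.

The *cost* of a cell is $1+\log(1/q)$, where $q$ is the probability that all its pieces accept. A *group* is a run of consecutive cells of total cost at most $\mu$.

**Lemma 3.6.** For every group, the output of $H$ satisfies all pieces in the group with probability at least $2^{-O(\mu^2)}$.

We first derive the theorems and then prove the five lemmas.

### 3.1 Proof of Theorems 3.1 and 1.2

Apply Lemma 3.5. The cells have total cost at most $2CL$, so $O(L/\mu)$ of them cost more than $\mu$. Greedily collect the other cells into $O(L/\mu)$ groups.

Consider a piece $f$ in a cell of cost more than $\mu$. It has $\mathbb E f\ge2^{-CL}$.

- If $f$ is 2-live, keep it.
- Otherwise, apply Lemma 3.2 and choose $i$ with $\mathbb E g_i\ge\mathbb E f/(n+1)$. Replace $f$ by the two events $X_i=h_i$ and $g_i=1$. They depend on adjacent intervals and together imply $f=1$.

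By Lemma 3.3, $G_3$ satisfies $X_i=h_i$ with probability at least $1/16$. By Lemma 2.6, it satisfies each of these 2-live programs with probability at least $2^{-(C+3)L}$. With probability $2^{-O(\mu\log L)}$, the header of $H$ is valid, begins with $(\log n,3)$, and $\varphi_1([n])=0$. In that case $H$ outputs a sample of $G_3$.

Together with Lemma 3.6 and $\mu^2=o(L)$, this gives a partition into $K=O(L/\mu)$ intervals $I_i$ and events $A_i$ with three properties. The event $A_i$ depends only on $I_i$. The events together imply that $P$ accepts. Finally, $H$ satisfies each $A_i$ with probability at least $p_0=2^{-(C+4)L}$.

For uniform $w_0,w_1$, the $2^\Lambda$ seeds $w_0+\sigma w_1$ are uniform and pairwise independent. By Chebyshev's inequality, all of them fail $A_i$ with probability at most $2^{-\Lambda}/p_0=2^{-16L}<1/K$. So for some $w_0,w_1$, every $i$ has a successful $\sigma_i$. This proves Theorem 3.1.

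Now let $f\not\equiv1$ be a width-4 ROBP with $\mathbb E f\ge\varepsilon$. Let $m_t$ be the least acceptance probability of a reachable state in layer $t$. This sequence is non-increasing, with $m_0\ge\varepsilon$ and $m_n=0$. Choose $a$ with $m_a-m_{a+1}\ge\varepsilon/n$.

Start from the state reached by $0^a$. In each layer $t>a$, turn a state attaining $m_t$ into $\bot$. The result is a 3-live program $P$ with $P(y)\le f(0^ay)$. Conditioned on a first visit to one of the removed states, $f$ accepts with probability at most $m_{a+1}$. Hence $\mathbb E P\ge m_a-m_{a+1}\ge\varepsilon/n$.

Apply Theorem 3.1, include $a$ in the seed, and overwrite the first $a$ output bits with zeros. This proves Theorem 1.2. ∎

### 3.2 Proof of Lemma 3.2

Let $h_i$ be the most likely live state in layer $i$. Then $\Pr[X_i=h_i]\ge1/6$, and in the first layer $h_i$ is the start state.

Let $g_i$ start from $h_i$ and accept if it realizes $A$ without visiting any $h_j$ with $i<j\le t$. When $A$ is death at step $t$, we take only $i<t$. In each layer $g_i$ needs at most two live states, so it is 2-live.

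Classifying the paths in $A$ by their last visit to some $h_i$ gives the identity. The two factors of each term are independent under a uniform input, which gives (3.1). ∎

### 3.3 Proof of Lemma 3.3

We complete each $f=f_i$ to a width-3 program $\bar f\ge f$. If $f$ is 2-live, let $\bar f=f$. Otherwise, work backward from the last layer. Redirect each edge that enters $\bot$ in layer $t$ to a live state $u_t$ whose acceptance probability in $\bar f$ is least.

The least acceptance probability in a layer is non-increasing in $t$. So the program $e_t$ that runs $\bar f$ from $u_t$ has $\mathbb E e_t\le\mathbb E\bar f$. Let $d_t$ indicate that $f$ dies at step $t$. Then
$$\bar f-f=\sum_td_te_t,\qquad\sum_t\mathbb E d_t\cdot\mathbb E e_t\le2\theta\,\mathbb E\bar f.$$

Let $q=\prod_i\mathbb E\bar f_i\ge2^{-\ell}$. Pointwise,
$$\prod_if_i\ \ge\ \prod_i\bar f_i-\sum_i(\bar f_i-f_i)\prod_{j\ne i}\bar f_j.\tag{3.2}$$

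The subtracted sum expands into at most $n$ terms $d_te_t\prod_{j\ne i}\bar f_j$, whose uniform expectations total at most $16\theta q$. Each term is a product of at most nine functions on disjoint intervals, and each of these has a cover. Multiplying the covers bounds the term by a sum of at most $(n+1)^9$ programs that are 2-live.

By Lemma 2.6(1), the expectation of the subtracted sum under $G_\ell$ is therefore at most
$$6^9\cdot16\theta q+n(n+1)^92^{-\Lambda}\le q/8+2^{-\ell-3}.$$
By Lemma 2.6(2), the expectation of $\prod_i\bar f_i$ is at least $q-2^{-\ell-2}$. So the right side of (3.2) has expectation at least $\frac78q-\frac382^{-\ell}\ge2^{-\ell-1}$. ∎

### 3.4 Proof of Lemma 3.4

Let $v(u)$ be the acceptance probability from state $u$. For a block $B=(a,b]$, let $\Delta_B=(v(X_a)-v(X_b))_+$.

Fix $J$, and let $y$ equal $r$ on $J$ and be uniform elsewhere. A block outside $J$ does not change the expectation of $v$. So for every $r$,
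$$(\mathbb E f-\mathbb E f')_+\le\sum_{B\subseteq J}\mathbb E[\Delta_B(y)\mid r].\tag{3.3}$$

We claim that $\Delta_B$ is at most a combination of $O(n^3)$ programs that are 2-live, with coefficients in $[0,1]$ and total expectation at most $36\,\mathbb E\Delta_B$.

Split according to the live state $s=X_a$ and the outcome of the block. The outcome is a live state in layer $b$, or death at a given step. If $f$ is 2-live, all these events are already 2-live. Otherwise, cover the event $X_a=s$ and distinguish two cases.

- If the block is survived from $s$ with probability at least $1/2$, cover each outcome. This loses a second factor of 6.
- If not, bound $(v(s)-v(X_b))_+$ by the constant $v(s)$. This loses at most a factor of 2, because the bound is attained upon death.

This proves the claim.

Fixing the positions outside $J$ keeps a program 2-live. So Lemma 2.6(1) gives $\mathbb E\Delta_B(y)\le36\,\mathbb E\Delta_B+O(n^32^{-\Lambda})$ for each $J$. Averaging (3.3), it remains to show that $\sum_B\mathbb E\Delta_B=O(L^4)$.

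By the triangle inequality, this sum is at most $\sum_t\mathbb E|v(X_t)-v(X_{t-1})|$. As in [BV10], relabel the two edges out of each state so that bit 1 leads to the larger value of $v$. The distribution of the path is unchanged. The relabelled program $F$ has width at most 4 and satisfies $|\hat F(\{t\})|=\mathbb E|v(X_t)-v(X_{t-1})|$. Theorem 2.2 finishes the proof. ∎

### 3.5 Proof of Lemma 3.5

Let $v(u)$ be the acceptance probability of $P$ from $u$. Let $z_t$ be a live state that maximizes $v$ in layer $t$, and put $V_t=v(z_t)$. Then $2^{-L}\le V_0\le\dots\le V_n=1$.

**The cells.** Put $\eta=\theta/4$. Mark position 1 and every $t$ with $\lfloor\log_{1+\eta}V_t\rfloor\ne\lfloor\log_{1+\eta}V_{t-1}\rfloor$. There are $O(L)$ marks.

Let $\mathcal D$ consist of $[n]$, the marked singletons, and both halves of each dyadic interval that has marks in both halves. Then $|\mathcal D|=O(L)$.

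For $D\in\mathcal D$, let $D'$ be the smallest dyadic interval containing all marks of $D$. Every member properly contained in $D$ lies in $D'$. Moreover, either $D'$ is a marked singleton or both its halves are members. So the region of $D$ is $D\setminus D'$, unless $D$ is itself a marked singleton.

The set $D\setminus D'$ consists of at most two intervals without marks. Take these intervals and the marked singletons as the cells. Their number is $N=O(L)$, and item 1 holds.

**Tame paths.** In an unmarked cell $(a,b]$ we have $V_b\le(1+\eta)V_a$. Call a state in layers $a,\dots,b$ *high* if its value $v$ is at least $(1-\theta)V_b$. From a high state $u$, the probability of surviving to layer $b$ is at least $v(u)/V_b\ge1-\theta$.

A path is *tame* in this cell if it uses only high states from its first visit to some $z_t$, $a\le t\le b$, through layer $b$. A path with no such visit is also tame.

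Start from $z_t$. Then $V_b-v(X_s)$, for $t\le s\le b$, is a nonnegative martingale with initial value at most $\eta V_b$. By the maximal inequality, the path stays high with probability at least $3/4$. Thus
$$\mathbb E\big[v(X_b)\mathbf 1[\text{stays high}]\big]\ge\tfrac34(1-\theta)V_b\ge v(z_t)/2.$$
Optional stopping at the first visit, or at $b$, now gives $\mathbb E[v(X_b)\mathbf 1[\text{tame}]\mid X_a]\ge v(X_a)/2$. Applying this to the cells in order,
$$\Pr[P\text{ accepts and the path is tame in all unmarked cells}]\ge2^{-L-N}.\tag{3.4}$$

**Records.** We parse a path from left to right. In a marked cell, record its bit. In an unmarked cell $(a,b]$, at the current layer $s<b$, proceed as follows.

- If the probability of dying in $(s,b]$ from $X_s$ is at most $\theta$, call $(s,b]$ the *final stage* and record $X_b$.
- Otherwise, let $t$ be least such that the probability of dying in $(s,t]$ from $X_s$ exceeds $\theta$. Call $(s,t]$ a *risky stage*, record $(X_{t-1},x_t)$, and continue from $t$.

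On a surviving path, each record takes at most six values. The earlier records determine the current layer, the current state and the next stage.

Given the past, a risky stage is survived with probability less than $1-\theta$. Let $Q=\lceil(L+N+1)/\theta\rceil$. The probability of surviving $Q$ risky stages is at most $2^{-L-N-1}$. There are at most $7^{Q+N}$ record sequences with fewer than $Q$ risky stages. By (3.4), one such sequence is produced by a set $\mathcal A$ of tame accepting inputs with
$$\Pr[\mathcal A]\ge2^{-L-N-1}7^{-Q-N}=2^{-O(L)}.$$
Fix this sequence.

**The pieces.** A marked cell carries the 2-live program that checks its bit. In an unmarked cell $(a,b]$, let $(s,t]$ be the last risky stage. The state $X_s$ is not high. By tameness, every path in $\mathcal A$ avoids $z_a,\dots,z_s$. Using the states determined by the records, take four pieces:

1. go from $X_a$ to $X_s$ avoiding every $z_i$, which is 2-live;
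2. go from $X_s$ to $X_{t-1}$, which is safe by the minimality of $t$;
3. check $x_t$, which is 2-live;
4. go from $X_t$ to $X_b$, which is the final stage and hence safe.

Omit empty pieces. If the cell has no risky stage, use only its final stage.

The endpoints match, so the pieces together force an accepting path. This gives item 2. Every input in $\mathcal A$ satisfies all pieces, and the pieces are independent under a uniform input. This gives item 3. ∎

### 3.6 Proof of Lemma 3.6

Let $D_1,\dots,D_m$ be the members of $\mathcal D$ whose regions meet the group, in order of non-decreasing length. The group has at most $\mu$ cells, so $m\le\mu$.

Let $R_j$ be the part of the region of $D_j$ inside the group. It carries at most eight pieces. Let $q_j$ be the probability that they all accept. Dyadic intervals are nested or disjoint, so
$$R_i\cap D_j=\varnothing\qquad\text{for }i>j.\tag{3.5}$$

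For $j\le m$, set $2^{e_j}=|D_j|$ and $\ell_j=\lceil\log(1/q_j)\rceil+8\le\mu+8$. For $j>m$, set $(e_j,\ell_j)=(0,1)$. This header is valid and occurs with probability $2^{-O(\mu\log L)}$. Condition on it.

Put $\tau=\theta2^{-\mu}/\mu$. We maintain two conditions after round $j$.

- All positions of $R_1,\dots,R_j$ are assigned, and their pieces accept.
- For every other piece of the group, the assignments so far have lowered its acceptance probability by at most $j\tau$. For a safe piece, the same holds for its survival probability.

Assume these conditions before round $j\le m$. Every piece initially accepts with probability at least $2^{-\mu}$, so each unfinished piece retains at least half of its acceptance probability. Each safe piece now dies with probability at most $2\theta$.

Condition on $\varphi_j(D_j)=0$, which has probability $2^{-3\mu}$. All unassigned positions of $R_j$ are then filled from $r_j$. The restricted pieces of $R_j$ all accept a uniform input with probability at least $2^{-8}q_j\ge2^{-\ell_j}$. By Lemma 3.3, they all accept $r_j$ with probability at least $2^{-\ell_j-1}$.

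By (3.5), each dyadic interval of length $2^{e_j}$ that meets a later piece differs from $D_j$. It is therefore selected with conditional probability $2^{-3\mu}$, and the selection is independent of $r_j$.

We track at most $8\mu$ probabilities. Survival is acceptance for the program in which all live final states accept, so Lemma 3.4 applies to each of them. By Markov's inequality, the chance that one of them drops by more than $\tau$ is at most
$$\frac{8\mu}{\tau}\cdot O(2^{-3\mu}L^4+n^42^{-\Lambda})\le2^{-\mu-10}\le2^{-\ell_j-2},$$
where we used $\mu/\log L\to\infty$.

So round $j$ maintains both conditions with probability at least $2^{-3\mu-\ell_j-2}$. The product over $j\le m$ is $2^{-O(\mu^2)}$. Later rounds do not change the group. ∎

## 4 Optimal Hitting Sets for Width Three

Theorem 1.3 follows from Theorem 2.5 and the next result, after adding $a$ to the seed.

**Theorem 4.1.** For every $L\ge\log n$, there is an explicit HSG with threshold $2^{-L}$ for $\mathrm{CNF}^\oplus$ whose seed length is $O(L)$.

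Again let $L$ be a large integer. Put $W_1=L$ and $W_{j+1}=\lceil0.81W_j+\log L\rceil$. Then
$$3\log L\le W_j\le0.81^{j-1}L+O(\log L).$$
We use $R=O(\log L)$ rounds, so $\sum_{j\le R}W_j=O(L)$.

> **Hitting set generator for $\mathrm{CNF}^\oplus$**
>
> 1. For $j=1,\dots,R$:
>    - Read the seed of a $(2W_j,4^{-W_j}/L)$-biased string of $n$ pairs of bits. Let $T_j$ be the set of positions whose pair is $11$.
>    - Read an integer $d_j$ in unary, and a flag. Let $k_j=n$ if the flag is set, and $k_j=(d_j+1)W_j$ otherwise.
>    - Read the seed of a $(k_j,\beta_j)$-biased string $y_j$, where $\beta_j=2^{-d_j-W_j}/(4L)$. Copy $y_j$ to the unassigned positions of $T_j$.
> 2. Read $d$ in unary and the seed of a $2^{-d-1}$-biased string. Fill the remaining positions from this string.
>
> Unused seed bits are ignored. If the seed runs out, output $0^n$.

By Theorem 2.1, round $j$ reads $O(d_j+W_j)$ bits, plus $O(L)$ if its flag is set. The last step reads $O(d+L)$ bits.

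### 4.1 Proof of Theorem 4.1

Fix a formula with acceptance probability at least $2^{-L}$. It has at most $L$ parity constraints, and the widths $r$ of its disjunctions satisfy $\sum2^{-r}\le L$. We describe a random seed that always produces a satisfying assignment and has expected length $O(L)$. Some successful seed then has length $O(L)$.

**The random seed.** Before round $j$, remove the satisfied clauses and shorten every disjunction to at most $W_j$ free literals. This can only shrink the set of solutions. Choose the seed of $T_j$ uniformly.

A clause *expires* if all its free variables lie in $T_j$. Let $d_j$ be the number of expiring clauses. Set the flag if an expiring parity has more than $W_j$ free variables.

Choose the seed of $y_j$ uniformly, conditioned on satisfying every expiring parity and one chosen literal of every expiring disjunction. These are $d_j$ affine equations on disjoint sets of variables, so the condition has probability at least $2^{-d_j}-\beta_j>0$. In the last step, let $d$ be the number of remaining clauses and satisfy them in the same way.

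**One round.** Consider a non-expiring disjunction with $i$ free variables in $T_j$. Under the conditioning, these $i$ literals are all false with probability at most
$$\frac{2^{-d_j-i}+\beta_j}{2^{-d_j}-\beta_j}\le(1+1/L)2^{-i}.$$
Each pattern of $T_j$ on at most $W_j$ positions is also at most $1+1/L$ times as likely as under independent selection with probability $1/4$.

Let $\lambda=(1+1/L)^2$. A disjunction of width $r$ thus expires with probability at most $\lambda4^{-r}$. It remains unsatisfied with width $i\ge1$ with probability at most
$$\lambda\binom ri(3/4)^i(1/8)^{r-i}.\tag{4.1}$$

**The potential.** Let $\psi(r)=4(2^{-r}-4^{-r})$. For $r\ge1$ we have $2\cdot2^{-r}\le\psi(r)\le4\cdot2^{-r}$, and
$$\sum_i\binom ri(3/4)^i(1/8)^{r-i}\psi(i)=4\big(2^{-r}-(5/16)^r\big)\le\psi(r)-4^{-r}.\tag{4.2}$$
Let $\Psi_j$ be the sum of $\psi$ over the disjunctions at the start of round $j$, after shortening. Then $\Psi_1\le4(L+1)$.

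By (4.1), a disjunction of width $r\le W_j$ remains with probability at most $\lambda(7/8)^r\le\lambda2^{-r}2^{0.81W_j}$. Shortening it for the next round adds at most $4\cdot2^{-W_{j+1}}$ to the potential. The expected addition is therefore at most $2\lambda\psi(r)/L$.

Let $d_j'$ be the number of expiring disjunctions. Combining these bounds with (4.2),
$$\mathbb E[\Psi_{j+1}+d_j']\le(1+O(1/L))\,\mathbb E\Psi_j.$$
Hence $\mathbb E\Psi_j=O(L)$ for all $j\le R$, and $\sum_j\mathbb E d_j'=O(L)$. Each parity expires at most once, so $\sum_j\mathbb E d_j=O(L)$. A given flag is set with probability at most $2L\cdot4^{-W_j}\le1/L$.

**The last step.** After $O(\log L)$ rounds we have $W_j=O(\log L)$. The disjunctions then contain at most $W_j2^{W_j}\Psi_j$ literals, which is $L^{O(1)}$ in expectation. In each later round, a literal stays free with probability at most $0.8$. So a suitable $R=O(\log L)$ gives $\mathbb E d\le L+1$.

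Summing all costs, the expected seed length is $O(L)$. ∎

## 5 The Base Generator

This section proves Lemma 2.6. Let $c$ be a large constant, and put $\beta=2^{-c\Lambda\log\Lambda}$. A *round* samples independent $\beta$-biased strings $D,T$ and fixes each free variable $x_i$ with $T_i=0$ to $D_i$.

> **Generator $G_\ell$**
>
> 1. Perform one round, followed by $\lfloor\log(10\Lambda)\rfloor+1$ phases of $t=\lceil\log\Lambda\rceil+20$ rounds each. Call the resulting restriction $\rho$.
> 2. Sample a $\beta$-biased string $Y$. Sample $Z$ from Theorem 2.4 with width $9^8$, $c\Lambda\log\Lambda$ colliding steps and error $2^{-\ell-3}$.
> 3. Fill the free variables from the direct sum $Y\oplus Z$.

The seed length is $O(\Lambda\log^3\Lambda+\ell\Lambda)$. The analysis rests on the following claim, whose implied constants do not depend on $c$.

**Claim 5.1.** For every width-3 ROBP $f$, there are Boolean functions $f^-\le f|_\rho\le f^+$, depending on $\rho$, such that:

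1. $\mathbb E_\rho\mathbb E[f^+-f^-]\le\Lambda2^{-2\Lambda}$;
2. $f^+$ and $f^-$ are width-9 ROBPs with $O(\Lambda\log\Lambda)$ colliding steps;
3. if $f$ is 2-live, then $\|\widehat{f^\pm}\|_1\le2^{O(\Lambda\log\Lambda)}$.

*Proof of Lemma 2.6.* By Theorem 2.3, $\rho$ preserves the expectation of a width-$3^8$ program, on average, up to $O(\log^2\Lambda)2^{-2\Lambda}$.

For a 2-live program, fix $Z$. By item 3, $Y\oplus Z$ fools $f^\pm$ with error at most $2^{-2\Lambda}$. By item 1, the total error is $O(\Lambda2^{-2\Lambda})\le2^{-\Lambda}$.

For a product of eight programs, use the bounds $\prod_if_i^-$ and $\prod_if_i^+$. Their expected gap is at most $8\Lambda2^{-2\Lambda}$. They have width $9^8$ and $O(\Lambda\log\Lambda)$ colliding steps, also after a shift by $Y$. So the total error is at most $2^{-\ell-3}+O(\Lambda2^{-2\Lambda})\le2^{-\ell-2}$. ∎

### 5.1 Proof of Claim 5.1

Append a fixed step that sends the accepting states to one state and the rejecting states to another. For a 2-live program, the latter state is $\bot$.

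A *cut* is a fixed step whose map is not a bijection. A colliding step whose variable is free is *active*. The cuts divide the program into *segments*, each ending in a cut.

The *entry set* of a segment is the image of the preceding cut. The entry set of the first segment initially consists of the start state. All entry sets have at most two states. A segment *merges* on an input if it maps its entry set to a single state. It is *merging* if it does so on some input.

We will modify the program as the rounds proceed. At each moment, $f^+$ accepts if some state of the first entry set leads to acceptance, and $f^-$ accepts if all of them do. Following two states at once computes $f^+$, $f^-$ and $f^+-f^-$ in width 9. Initially $f^+=f^-=f$.

**Merging segments.** A merging segment with at most $r$ active steps merges with probability at least $2^{-6r-5}$.

To see this, consider the random permutation computed by a run of non-colliding steps, as in [BRRY14]. Its least nonzero probability can decrease only when its support grows, and then by at most a factor 2. The support lies in $S_3$, so this probability is at least $2^{-5}$. We can force a merge by prescribing at most $r$ bits and $r+1$ such permutations.

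**Non-merging segments.** In each layer of such a segment, join two states if the two entry states can reach them on a common input. Any fixed continuation to the end of the segment properly 2-colours this graph. On three vertices, the edges form a connected graph. So the colouring of the non-isolated states is unique up to exchanging the colours.

Each transition map sends edges to edges, so it either preserves all colours or exchanges all colours. We can therefore *rewrite* the segment so that every step before its cut swaps or fixes the two entry states, and fixes the third state. Its action on the entry set and the image of its cut are unchanged, and it has no active steps.

In a 2-live program, one of the two entry states is $\bot$. The action is then independent of the input, and we rewrite using identity steps, keeping $\bot$ absorbing.

**Trimming.** Given $r$, call a segment *short* if it has at most $r$ active steps. Put $m_r=2\Lambda\cdot2^{6r+5}$. To *trim*, first rewrite all non-merging segments. If there are more than $m_r$ short merging segments, delete everything before the last $m_r$ of them. The new first segment keeps its entry set.

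A deletion can only increase $f^+$ and decrease $f^-$. Afterward they differ only if no segment merges, so
$$\mathbb E[f^+-f^-]\le(1-2^{-6r-5})^{m_r}\le2^{-2\Lambda}.$$
After trimming, at most $m_r$ short segments have active steps.

**The first round.** Let $r_0=10\Lambda$. An active step becomes a cut if $T_i=0$ and $D_i$ takes a suitable value. The indicator that this event fails has Fourier $\ell_1$ norm at most 2. So $r_0$ given active steps produce no cut with probability at most $(3/4)^{r_0}+2^{r_0}\beta\le2^{-3\Lambda}$.

Take a union bound over the at most $n$ runs of $r_0$ consecutive active steps. Except with probability $2^{-2\Lambda}$, every segment now has at most $r_0$ active steps.

**The phases.** The phases use $r=r_0,\lfloor r_0/2\rfloor,\dots,1$. Our invariant is that the segments with more than $r$ active steps contain at most $s$ active steps in total. Initially $s=0$.

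Trim with parameter $r$ and then perform the $t$ rounds. Rounds only subdivide segments and remove active steps. Any $q$ given free variables all stay free with probability at most $(2^{-q}+\beta)^t\le2^{-tq}+t\beta$.

Put $r'=\lfloor r/2\rfloor+1$ and $\kappa=\lceil2\Lambda/r\rceil$, so that $\kappa r\le12\Lambda$. The probability that $\kappa$ short segments each keep at least $r'$ active steps is at most
$$(m_r2^r)^\kappa\big(2^{-tr'\kappa}+t\beta\big)\le2^{-3r\kappa}+2^{O(\Lambda\log\Lambda)}\beta\le2^{-2\Lambda}.$$
Here we used $m_r2^r=\Lambda2^{7r+6}$ and $2^{-tr'}\le\Lambda^{-1}2^{-10(r+1)}$. Outside this event, the invariant holds with parameters $\lfloor r/2\rfloor$ and $s+12\Lambda$.

After the last phase, at most $s=O(\Lambda\log\Lambda)$ active steps remain. Trim once more with $r=0$. If the first round or any phase fails, instead set $f^-=0$ and $f^+=1$.

**Verifying the claim.** Each round increases the expected gap by at most $2^{-2\Lambda}$, by Theorem 2.3. The same bound holds for each trimming and each possible failure. There are $O(\log^2\Lambda)$ of these in total, which gives item 1.

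At most $64\Lambda+s$ merging segments remain. In each non-merging segment, replace the cut by a bijection that agrees with it on the two states that can reach it. This leaves at most $64\Lambda+2s$ colliding steps, and following two states at once creates no others. This gives item 2.

Finally, suppose that $f$ is 2-live. The image of every cut contains $\bot$ and at most one live state. So $f^+$ is the product, over the segments, of the indicator that the segment has a live entry state and that this state survives.

A non-colliding step can only swap or fix the two live states. The indicator of a segment with $j$ active steps is thus a function of $j$ bits and $j+1$ parities. Its Fourier $\ell_1$ norm is at most 1 if $j=0$, and at most $2^{(2j+1)/2}\le4^j$ otherwise. Hence $\|\widehat{f^+}\|_1\le4^s$. The function $f^-$ is $0$ if a deletion occurred, and equals $f^+$ otherwise. This gives item 3. ∎

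## References

- [BDVY13] A. Bogdanov, Z. Dvir, E. Verbin, A. Yehudayoff. Pseudorandomness for width-2 branching programs. *Theory of Computing*, 2013.
- [BRRY14] M. Braverman, A. Rao, R. Raz, A. Yehudayoff. Pseudorandom generators for regular branching programs. *SIAM J. Comput.*, 2014.
- [BV10] J. Brody, E. Verbin. The coin problem and pseudorandomness for branching programs. FOCS 2010.
- [CDG26] G. Cohen, D. Doron, N. Goldgraber. A forward–backward weight analysis of INW for permutation branching programs. arXiv:2607.18168.
- [CHL26] X. Chen, S. Huang, X. Li. Explicit min-wise hash families with optimal size. 2026; arXiv version October 2025.
- [CHRT18] E. Chattopadhyay, P. Hatami, O. Reingold, A. Tal. Improved pseudorandomness for unordered branching programs through local monotonicity. STOC 2018.
- [DH25] D. Doron, W. Hoza. Implications of better PRGs for permutation branching programs. RANDOM 2025.
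- [DHH20] D. Doron, P. Hatami, W. Hoza. Log-seed pseudorandom generators via iterated restrictions. CCC 2020.
- [FK18] M. Forbes, Z. Kelley. Pseudorandom generators for read-once branching programs, in any order. FOCS 2018.
- [GMRTV12] P. Gopalan, R. Meka, O. Reingold, L. Trevisan, S. Vadhan. Better pseudorandom generators from milder pseudorandom restrictions. FOCS 2012; arXiv:1210.0049.
- [HZ20] W. Hoza, D. Zuckerman. Simple optimal hitting sets for small-success RL. *SIAM J. Comput.*, 2020.
- [MRT19] R. Meka, O. Reingold, A. Tal. Pseudorandom generators for width-3 branching programs. STOC 2019; arXiv:1806.04256.
- [Nis92] N. Nisan. Pseudorandom generators for space-bounded computation. *Combinatorica*, 1992.
- [NN93] J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. *SIAM J. Comput.*, 1993.
- [NZ96] N. Nisan, D. Zuckerman. Randomness is linear in space. *J. Comput. Syst. Sci.*, 1996.
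- [Ope26] OpenAI. Exact derandomization of logarithmic space: L = RL = BPL. Preprint, 2026.
- [ŠŽ21] J. Šíma, S. Žák. A polynomial-time construction of a hitting set for read-once branching programs of width 3. *Fundamenta Informaticae*, 2021.
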